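\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\law}{\operatorname{law}}
\newcommand{\unif}{\operatorname{unif}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Iso}{\operatorname{Iso}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\LO}{\operatorname{LO}}
\newcommand{\M}{\mathbb M}
\newcommand{\cW}{\mathcal W}

\title[The homogeneous dual Ramsey theorem]{The homogeneous dual Ramsey theorem, Euclidean simplices, and a counterexample to the unique ergodicity problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
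We prove the homogeneous dual Ramsey conjecture of Kechris, Soki\'c and Todorcevic and disprove its dyadic variant. We deduce that ordered affinely independent Euclidean metric spaces form a Ramsey class, a problem going back to Kechris, Pestov and Todorcevic. This yields an amenable Polish group whose universal minimal flow is metrizable but not uniquely ergodic, answering a question of Angel, Kechris and Lyons. The main step is a Hales--Jewett theorem for arbitrary finite groups in which the proportion of active coordinates is prescribed exactly. It contains the block sets conjecture of Leader, Russell and Walters.
\end{abstract}

\maketitle

\section{Introduction}

A class of finite ordered structures is \emph{Ramsey} if for all $A,B$ in the class and all $r$ there is $C$ in the class such that every $r$-colouring of the copies of $A$ in $C$ is constant on the copies lying in some copy of $B$. Kechris, Pestov and Todorcevic \cite{KPT} showed that for Fra\"iss\'e classes this is equivalent to extreme amenability of the automorphism group of the limit, and they used it to compute universal minimal flows.

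Two of their motivating examples, the measure algebra and Hilbert space, have stayed outside this theory. Their groups are extremely amenable by concentration of measure \cite{GiP,GM}, but concentration gives only approximate Ramsey statements. We prove the exact ones.

\subsection*{Measure algebras}
A \emph{$k$-equipartition} of $[N]=\{1,\dots,N\}$ is a partition into $k$ parts of equal size. An ordering of a finite Boolean algebra is \emph{natural} if it is induced antilexicographically by an ordering of the atoms.

\begin{main}\label{A}
Let $k$ divide $m$ and let $r\ge1$. There is a multiple $N$ of $m$ such that, for every $r$-colouring of the $k$-equipartitions of $[N]$, all $k$-equipartitions coarsening some $m$-equipartition have the same colour.

More generally, the naturally ordered finite Boolean algebras with a strictly positive probability measure form a Ramsey class, and so do those whose measure takes rational values.
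\end{main}

The first assertion was posed by Kechris, Soki\'c and Todorcevic \cite{KST}. Without the equal-size condition it is the Graham--Rothschild theorem \cite{GR}. Approximate versions were known \cite{KST,FLMT}. A proof was announced in \cite{Mi}, but the later sources \cite[\S8.1.4]{HK} and \cite{BKT} treat the problem as open. The variant for dyadic measure algebras \cite{KST,HK} turns out to be false (Proposition~\ref{dyadic}).

\subsection*{Hilbert space}
A \emph{simplex} is a finite metric space isometric to an affinely independent subset of a Euclidean space.

\begin{main}\label{B}
For every dense set $D\subseteq(0,\infty)$, the linearly ordered simplices with nonzero distances in $D$ form a Ramsey class.
\end{main}

This answers a question that originates in \cite[\S11(B)]{KPT} and was made explicit by Nguyen Van Th\'e \cite{NVT}; see also \cite[Question 8.4]{HK}. The case in which single points are coloured is the theorem of Frankl and R\"odl \cite{FR}, which was sharpened by Matou\v sek and R\"odl \cite{MR}.

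\subsection*{Unique ergodicity}
Angel, Kechris and Lyons \cite{AKL} asked whether every amenable Polish group with metrizable universal minimal flow is \emph{uniquely ergodic}, meaning that each minimal flow has exactly one invariant probability measure. Unique ergodicity was known for $S_\infty$ \cite{GW} and for many other automorphism groups \cite{AKL}, and Jahel and Tsankov \cite{JT} proved a general positive result for a large family of $\aleph_0$-categorical structures. We show that the answer is negative.

\begin{main}\label{C}
Let $\M$ be the Fra\"iss\'e limit of the simplices with rational distances. Give $\Iso(\M)$ the topology of pointwise convergence on the discrete set $\M$. The universal minimal flow of this Polish group is the metrizable space $\LO(\M)$ of all linear orders on $\M$. The group is amenable and is not uniquely ergodic.
\end{main}

The structure $\M$ is not $\aleph_0$-categorical, and we do not settle the problem for that subclass.

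\subsection*{Finite groups}
Everything rests on the following theorem. Let a finite group $G$ act transitively on a set $Y$, on the right. For $y\in Y$ define $\ev_y\colon G\sqcup Y\to Y$ by $\ev_y(a)=ya$ for $a\in G$ and $\ev_y(y')=y'$ for $y'\in Y$.

\begin{main}\label{D}
For every rational $\alpha\in(0,1)$ and every $r$ there is $N$ with the following property. For every $r$-colouring of $Y^N$ there is $w\in(G\sqcup Y)^N$, containing each element of $G$ exactly $\alpha N/|G|$ times, such that $\{\ev_y\circ w:y\in Y\}$ is monochromatic.
\end{main}

For solvable groups, Kanellopoulos and Karamanlis \cite{KK}, following K\v r\'i\v z \cite{Kr}, obtained a number of active coordinates that is fixed in advance. P\'alv\"olgyi \cite{Pa} made their proportion close to $1$ for solvable groups and asked whether this is possible for all finite groups. An appendix to \cite{Pa} also claims some particular non-solvable cases.

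Theorem~\ref{D} contains the block sets conjecture of Leader, Russell and Walters \cite{LRW}. Take $G=\Sym(m)$, let $Y$ be the set of rearrangements of a template in $[q]^m$, and pull back a colouring of $[q]^N$ along $y\mapsto y(1)$. The positions of the letters $a\in G$ with $a(1)=j$ form the $j$th block of a monochromatic block set, and each block has size $\alpha N/m$. The geometric consequence of that conjecture, that finite transitive sets are Euclidean Ramsey, was recently obtained in \cite{OAI}.

\subsection*{Method}
The Hales--Jewett theorem gives no control of $\alpha$. We show that colourings cannot detect $\alpha$. A commutator argument produces two configurations with different proportions of active coordinates that no colouring can distinguish. The law of large numbers then amplifies this difference, and the Hales--Jewett theorem is applied last.

Several ideas have antecedents. Imposing identities one at a time, in such a way that earlier ones persist, is the scheme of \cite{Kr,KK}. Lemma~\ref{union} is modelled on the commutator argument for subdirect products of groups that surject onto pairs of factors, as in \cite{BHMS}. The plan of correcting the size of a Hales--Jewett line by equivalent configurations of different sizes was prompted by my recollection of \cite{OAI}. No result of these papers is used. The only Ramsey theorems we need are those of Ramsey, Hales--Jewett and Graham--Rothschild.

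\section{Weighted words}

A \emph{word} over a finite set $A$ is a finite sequence $w=((a_1,\theta_1),\dots,(a_n,\theta_n))$ of letters $a_l\in A$ with positive rational weights $\theta_l$ of sum $1$. Its \emph{law} is $\sum_l\theta_l\delta_{a_l}$. We regard elements of $A^N$ as words with equal weights.

Let $\Lambda(A)$ be the discrete set of words, and $\beta\Lambda(A)$ the compact Hausdorff space of ultrafilters on it. Words are identified with principal ultrafilters. An ultrafilter \emph{has law $\mu$} if it contains the set of words of law $\mu$. These ultrafilters form a compact set $U_\mu(A)$, and we put $U(A)=\bigcup_\mu U_\mu(A)$. Thus all laws are exact and rational.

A map $f\colon A\to A'$ acts on words letter by letter. This action extends continuously and functorially to ultrafilters, and we write it $p\mapsto fp$. It pushes laws forward.

\subsection*{Substitution}
Let $I$ be finite and let $p_i\in U(A)$ for $i\in I$. For a word $w=((i_1,\theta_1),\dots,(i_n,\theta_n))$ over $I$, put
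\[
w[i\mapsto p_i]=\lim_{x_1\to p_{i_1}}\cdots\lim_{x_n\to p_{i_n}}(\theta_1x_1)^\frown\cdots{}^\frown(\theta_nx_n).
\]
Here the word on the right is obtained by multiplying the weights of $x_l$ by $\theta_l$ and concatenating. For $t\in U(I)$ put $t[i\mapsto p_i]=\lim_{w\to t}w[i\mapsto p_i]$. For $f\colon A\to A'$, $\phi\colon I\to J$ and $q_j\in U(A)$ we have
\begin{align}
\law(t[i\mapsto p_i])&=\textstyle\sum_i\law(t)(i)\,\law(p_i),\tag{S1}\\
f(t[i\mapsto p_i])&=t[i\mapsto fp_i],\tag{S2}\\
t[i\mapsto q_{\phi(i)}]&=(\phi t)[j\mapsto q_j].\tag{S3}
\end{align}
Indeed, (S1) holds because each $U_\mu(A)$ is closed, and (S2) holds because $f$ is continuous and commutes with concatenation. Property (S3) holds by definition when $t$ is a word, and it passes to the limit. We use no associativity of substitution.

\subsection*{Colourings}
Let $E$ be a nonempty set of maps $B\to A$ between finite sets. Call $\cW\subseteq\Lambda(B)$ \emph{$E$-Ramsey} if for every finite colouring $c$ of $\Lambda(A)$ there is $w\in\cW$ such that $\{ew:e\in E\}$ is monochromatic.

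The colour $c(p)$ of an ultrafilter $p$ is the colour whose class belongs to $p$. To find such a $w$ for a given $c$, it is enough to find an ultrafilter $p\ni\cW$ for which all $ep$ have the same colour. If $X$ is the class of that colour, then $\cW\cap\bigcap_e e^{-1}X$ belongs to $p$ and so is nonempty.

If $N$ is a common denominator of the weights of $w\in\Lambda(B)$, let $w^{(N)}\in B^N$ be obtained by repeating each letter of weight $\theta$ exactly $N\theta$ times. This preserves the law and the order in which the letters first occur.

\begin{lemma}\label{compact}
\emph{(a)} $\cW$ is $E$-Ramsey if and only if there is an ultrafilter $p\ni\cW$ such that $ep$ is independent of $e\in E$.

\emph{(b)} If $\cW$ is $E$-Ramsey, then for every $r$ there is $N$ such that every $r$-colouring of $A^N$ is constant on $\{e\circ w^{(N)}:e\in E\}$ for some $w\in\cW$ for which $w^{(N)}$ is defined.
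\end{lemma}

\begin{proof}
(a) Sufficiency was just shown. Conversely, let $\cW_c$ be the set of $w\in\cW$ that work for $c$. Taking products of colourings shows that these sets have the finite intersection property. Let $p$ contain all of them. For $X\subseteq\Lambda(A)$, the sets $e^{-1}X$ have the same intersection with $\cW_{1_X}\in p$. So whether $X\in ep$ does not depend on $e$.

(b) By compactness of $[r]^{\Lambda(A)}$, one finite subset of $\cW$ suffices for all $r$-colourings. Let $N$ be a common denominator of its weights. Colour $x\in\Lambda(A)$ by the colour of $x^{(N)}$ when this is defined, and arbitrarily otherwise.
\end{proof}

The next lemma is a version of the known fact that Kneser graphs with a fixed ratio below $1/2$ have unbounded chromatic number. The shift argument is in the spirit of \cite{MR}. Let $\pi_1,\pi_2\colon\{0,1\}^2\to\{0,1\}$ be the projections.

\begin{lemma}\label{swap}
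For every $\varepsilon>0$ there is $s\in U(\{0,1\}^2)$ with $\pi_1s=\pi_2s$ whose law gives $01$ and $10$ the same mass $\kappa/2$, where $\kappa>1-\varepsilon$.
\end{lemma}

\begin{proof}
Fix $\ell$ with $2/(\ell+1)<\varepsilon$, and let $M>\ell$. To a set $Q=\{q_1<\dots<q_\ell\}\subseteq[M]$ assign a sequence $x_Q\in\{0,1\}^{M!}$, indexed by the permutations $\omega$ of $[M]$ in a fixed order. Its entry at $\omega$ is the parity of the index $i$ that maximizes $\omega(q_i)$.

For $q_0<\dots<q_\ell$, regard the pair $(x_{\{q_0,\dots,q_{\ell-1}\}},x_{\{q_1,\dots,q_\ell\}})$ as a word over $\{0,1\}^2$. Its law $\nu$ depends only on $\ell$. The two marginals agree, so $\nu(01)=\nu(10)$. The two entries at $\omega$ differ whenever the maximum of $\omega$ on $\{q_0,\dots,q_\ell\}$ is attained at neither $q_0$ nor $q_\ell$. Hence $\nu(01)+\nu(10)>1-\varepsilon$.

Given a finite colouring of $\Lambda(\{0,1\})$ and a large $M$, Ramsey's theorem gives $q_0<\dots<q_\ell$ for which the two sequences have the same colour. So the words of law $\nu$ form a $\{\pi_1,\pi_2\}$-Ramsey set. Apply Lemma~\ref{compact}(a).
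\end{proof}

\section{Proof of Theorem~\ref{D}}

By Lemma~\ref{compact} it suffices to prove the following.

\begin{theorem}\label{group}
Let a finite group $G$ act transitively on $Y$, and let $\alpha\in(0,1)$ be rational. There is $t\in U(G\sqcup Y)$ with law $\alpha\unif_G+(1-\alpha)\unif_Y$ such that $\ev_yt$ is independent of $y\in Y$.
\end{theorem}

We fix $G$ and use induction on $|Y|$. The case $|Y|=1$ is trivial. For the rest of this section, assume the theorem for all transitive $G$-sets smaller than $Y$.

A \emph{term} in a finite set $V$ of variables is an element $P\in U(V\times G)$ whose law has the form $\gamma\otimes\unif_G$. We call $\gamma$ the \emph{weight} of $P$. For $z\in Y^V$ define
\[
e_z\colon V\times G\to Y,\quad e_z(v,a)=z_va,\qquad\text{and}\qquad P(z)=e_zP\in U(Y).
\]
Two terms are \emph{equivalent}, written $P\equiv P'$, if $P(z)=P'(z)$ for all $z$. The central step is the following.

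\begin{proposition}\label{gap}
There are equivalent terms in two variables that have different weights.
\end{proposition}

\subsection{A commutative operation}
Let $W$ be the set of terms in the variables $\{1,2\}$. For $K\in W$, let $\deg K$ be the weight of the variable $1$. Call $C\in W$ a \emph{constant} if $\deg C=0$. In that case $C(x,y)$ does not depend on $x$, and we write it $C(y)$.

For $b=(i,a)\in\{1,2\}\times G$, let $K^b$ be the image of $K$ under the map $(1,g)\mapsto(i,ag)$, $(2,g)\mapsto(2,g)$. Then
\begin{equation}\label{translate}
K^b(z)=K(e_z(b),y)\qquad\text{for } z=(x,y).
\end{equation}
We have $\deg K^{(1,a)}=\deg K$, and $K^{(2,a)}$ is a constant. Put
\[
X_y=\{K(x,y):K\in W,\ x\in Y\}.
\]
By \eqref{translate} and transitivity, every element of $X_y$ equals $C(y)$ for some constant $C$.

An \emph{operation} with \emph{coefficient} $\lambda\in\mathbb Q_{>0}$ is a map $f\colon W^n\to W$ such that
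\begin{enumerate}
\item[(O1)] $\deg f(K_1,\dots,K_n)=\lambda\sum_i\deg K_i$;
\item[(O2)] for each $y$ there is a map $f_y\colon X_y^n\to X_y$ such that, for all $K_i$ and $x$,
\[
f(K_1,\dots,K_n)(x,y)=f_y(K_1(x,y),\dots,K_n(x,y)).
\]
\end{enumerate}
For example, suppose the law of $t\in U([n]\sqcup J)$ gives all $i\in[n]$ the same positive mass, and fix constants $C_j$ for $j\in J$. Then $t[i\mapsto K_i,\ j\mapsto C_j]$ defines an operation, by (S1) and (S2).

\begin{lemma}\label{comm}
There is a binary operation $*$ with coefficient $1/4$ such that every $*_y$ is commutative.
\end{lemma}

\begin{proof}
The binary operations with coefficient $1/4$ form a subset of the compact space
\[
\prod_{K,L\in W}\{P\in W:\deg P=(\deg K+\deg L)/4\}.
\]
This subset is closed. Indeed, (O2) says that $(K*L)(x,y)=(K'*L')(x',y)$ whenever $K(x,y)=K'(x',y)$ and $L(x,y)=L'(x',y)$, and each such equation is a closed condition. Each requirement
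\begin{equation}\label{req}
(K*L)(z)=(L*K)(z)
\end{equation}
is also closed. So it suffices to meet any finite set of requirements.

Start with the operation of coefficient $1/2$ that substitutes $K,L$ into the word $12$. Suppose we have an operation $*$ with coefficient $\lambda$ and want to meet \eqref{req} for $K_0$, $L_0$ and $z=(x,y)$. Put $p_0=(K_0*L_0)(z)$ and $p_1=(L_0*K_0)(z)$, and choose constants with $C_i(y)=p_i$. With $s$ from Lemma~\ref{swap}, define
\[
K*'L=s[00\mapsto C_0,\ 01\mapsto K*L,\ 10\mapsto L*K,\ 11\mapsto C_1].
\]
This is an operation with coefficient $\kappa\lambda$. By (S2) it meets every requirement that $*$ meets. By (S2) and (S3),
\[
(K_0*'L_0)(z)=(\pi_1s)[i\mapsto p_i]=(\pi_2s)[i\mapsto p_i]=(L_0*'K_0)(z).
\]
Taking $\kappa$ close to $1$, we meet all the given requirements with a coefficient $\lambda>1/4$. Finally, substitute $K*L$ and a fixed constant into a two-letter word with weights $1/(4\lambda)$ and $1-1/(4\lambda)$. This keeps the requirements and makes the coefficient $1/4$.
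\end{proof}

Fix this operation. When $y$ is understood we write $pq$ for $p*_yq$. This product need not be associative.

\subsection{The commutator argument}
Let $T\subseteq Y^2\cup\{\deg\}$. Say that $K,K'\in W$ \emph{agree on $T$} if $K(z')=K'(z')$ for all $z'\in T\cap Y^2$ and, in case $\deg\in T$, also $\deg K=\deg K'$.

For $z=(x,y)$, let $\Gamma(z,T)$ be the graph on $X_y$ that joins $K(z)$ to $K'(z)$ whenever $K,K'$ agree on $T$. Every vertex has a loop. Conditions (O1) and (O2) give the following property for every operation $f$.
\begin{enumerate}
\item[(L)] If $p_i$ is adjacent to $p_i'$ in $\Gamma(z,T)$ for all $i$, then $f_y(p_1,\dots,p_n)$ is adjacent to $f_y(p'_1,\dots,p'_n)$. Consequently the same holds with ``in the same component as'' in place of ``adjacent to''.
\end{enumerate}

For $L\in W$ put $Z_y(L)=\{L(u,y):u\in Y\}$. Call $L$ \emph{$(z,T)$-connected} if $Z_y(L)$ lies in one component of $\Gamma(z,T)$. Call it \emph{$(z,T)$-tight} if $Z_y(L)$ is a clique.

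A \emph{refinement} of $L$ is a term obtained from $L$ by finitely many steps of the form
\[
L\longmapsto L'=f(L^{(1,a_1)},\dots,L^{(1,a_n)}),
\]
where $f$ is an operation and $a_i\in G$. Here $L'(u,y)=f_y(L(ua_1,y),\dots,L(ua_n,y))$. By (L), refinement preserves $(z,T)$-tightness for all $z$ and $T$. It also preserves positivity of the degree. In the next three lemmas, $z=(x,y)$.

\begin{lemma}\label{shorten}
A $(z,T)$-connected term has a $(z,T)$-tight refinement.
\end{lemma}

\begin{proof}
Suppose $p_0,\dots,p_n$ is a shortest path from $L(u,y)$ to $L(u',y)$ and $n\ge2$. Choose a constant with $C(y)=p_1$ and refine $L$ to $L*C$. By (L) and commutativity,
\[
p_0p_1,\quad p_1p_2=p_2p_1,\quad p_3p_1,\quad\dots,\quad p_np_1
\]
is a walk of length $n-1$ between the new values at $u$ and $u'$. By (L), the distance does not increase for any other pair of points of $Y$. Repeat until all distances are at most $1$.
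\end{proof}

Call $z,z'\in Y^2$ \emph{similar} if the surjections $e_z,e_{z'}\colon\{1,2\}\times G\to Y$ have the same fibres. The next lemma is the only place where the induction hypothesis is used.

\begin{lemma}\label{single}
If $z,z'$ are not similar, then every $L\in W$ has a $(z,\{z'\})$-tight refinement.
\end{lemma}

\begin{proof}
Consider the equivalence relation on $Y$ generated by the pairs $(e_z(b),e_z(b'))$ with $e_{z'}(b)=e_{z'}(b')$. It is $G$-invariant, because both maps are equivariant for the action $(i,a)g=(i,ag)$. It is not equality. Otherwise the fibres of $e_{z'}$ would refine those of $e_z$, and since both maps have $|Y|$ fibres, $z$ and $z'$ would be similar. So the quotient $u\mapsto\bar u$ maps $Y$ onto a smaller transitive $G$-set $\bar Y$.

If $e_{z'}(b)=e_{z'}(b')$, then $L^b$ and $L^{b'}$ agree at $z'$ by \eqref{translate}. Hence $L(e_z(b),y)$ and $L(e_z(b'),y)$ are adjacent in $\Gamma=\Gamma(z,\{z'\})$. The $\Gamma$-component of $L(u,y)$ therefore depends only on $\bar u$. For each $v\in\bar Y$, choose a vertex $q_v$ in the corresponding component and a constant with $C_v(y)=q_v$.

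Take $t\in U(G\sqcup\bar Y)$ from Theorem~\ref{group} for $\bar Y$, with $\alpha=1/2$. Consider the operation
\[
f((K_a)_{a\in G})=t[a\mapsto K_a,\ v\mapsto C_v]
\]
and the refinement $L'=f((L^{(1,a)})_{a\in G})$. By (L), the vertex $L'(u,y)=f_y((L(ua,y))_a)$ lies in the same component as
\[
f_y((q_{\bar ua})_a)=t[a\mapsto q_{\bar ua},\ v\mapsto q_v]=(\ev_{\bar u}t)[v\mapsto q_v].
\]
The last expression is independent of $u$. So $L'$ is $(z,\{z'\})$-connected, and Lemma~\ref{shorten} applies.
\end{proof}

\begin{lemma}\label{union}
If $L$ is both $(z,T)$-tight and $(z,T')$-tight, then it has a $(z,T\cup T'\cup\{\deg\})$-tight refinement.
\end{lemma}

\begin{proof}
Let $\Gamma=\Gamma(z,T\cup T'\cup\{\deg\})$. Put $Z^0=Z_y(L)$ and $Z^{j+1}=\{pq:p,q\in Z^j\}$. By (L), each $Z^j$ is a clique in both $\Gamma(z,T)$ and $\Gamma(z,T')$. We first show that
\begin{equation}\label{medial}
(p_1p_2)(p_3p_4)\ \text{ and }\ (p_1p_3)(p_2p_4)\ \text{ are adjacent in $\Gamma$ whenever } p_1,\dots,p_4\in Z^j.
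\end{equation}
Choose terms with $K_i(z)=p_i$ such that $K_2,K_3$ agree on $T$ and $K_1,K_4$ agree on $T'$. Compare
\[
(K_1*K_2)*(K_3*K_4)\qquad\text{and}\qquad(K_1*K_3)*(K_2*K_4).
\]
They have the same degree. They agree on $T$ because $K_2,K_3$ do. They agree on $T'$ because $K_1,K_4$ do and every commutative product satisfies $(ab)(ca)=(ac)(ba)$. This proves \eqref{medial}.

Let $\tau_h$ denote the product of $2^h$ arguments, bracketed as a complete binary tree. We claim that, for arguments in $Z^0$, permuting the arguments does not change the $\Gamma$-component of $\tau_h$. For $h\le1$ this is commutativity. Let $h\ge2$. The permutations that preserve the component for all arguments in $Z^0$ form a group. By induction and (L), this group contains all permutations of each half. By \eqref{medial}, it contains the exchange of the second and third quarters. Conjugating a transposition between the first two quarters by this exchange gives a transposition between the two halves. So the group is the full symmetric group.

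Now list $G=\{a_1,\dots,a_n\}$, take $2^h\ge n$, and let $C=L^{(2,1_G)}$. Then $C$ is a constant and $C(y)\in Z^0$. The term
\[
L'=\tau_h(L^{(1,a_1)},\dots,L^{(1,a_n)},C,\dots,C)
\]
is a refinement of $L$. By transitivity, the multiset $\{ua_1,\dots,ua_n\}$ does not depend on $u\in Y$. The claim thus shows that all $L'(u,y)$ lie in one component of $\Gamma$. Apply Lemma~\ref{shorten}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{gap}]
Let $R\subseteq Y^2$ contain one point from each similarity class. For $z\in R$ put $T_z=(R\setminus\{z\})\cup\{\deg\}$. Start with any term of positive degree; it is $(z,\emptyset)$-tight for every $z$. Repeated use of Lemmas~\ref{single} and~\ref{union} gives a term $L$ of positive degree that is $(z,T_z)$-tight for all $z\in R$.

Put $P=L$ and $P'=L^{(2,1_G)}$. Then
\begin{equation}\label{inv}
\deg P\ne\deg P',\quad\text{and $P(z),P'(z)$ are adjacent in $\Gamma(z,T_z)$ for all $z\in R$.}
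\end{equation}
Given any pair satisfying \eqref{inv} and a point $z\in R$, choose $K,K'$ agreeing on $T_z$ with $K(z)=P(z)$ and $K'(z)=P'(z)$. Replace $(P,P')$ by
\[
(P*K',\ P'*K).
\]
The new terms agree at $z$ by commutativity. At every other $z'\in R$ we have $K(z')=K'(z')$. So adjacency at $z'$ is preserved, and so is equality if it held before. Since $\deg K=\deg K'$, the difference of degrees is divided by $4$. Thus \eqref{inv} still holds.

After treating every $z\in R$, we have terms of different degrees that agree on $R$. If $z'$ is similar to $z$, then $e_{z'}=\pi\circ e_z$ for a permutation $\pi$ of $Y$, so agreement at $z$ implies agreement at $z'$. Hence the terms are equivalent.
\end{proof}

\subsection{Amplification}

\begin{proposition}\label{amplify}
Given finitely many strictly positive rational probability vectors on a finite set $V$, there are pairwise equivalent terms in $V$ having these vectors as weights.
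\end{proposition}

\begin{proof}
We use three constructions.

\emph{Renaming.} For $\phi\colon V_1\to V_2$ and a term $P$ in $V_1$, the term $(\phi\times\mathrm{id})P$ has value $P(z\circ\phi)$ at $z$. So renaming preserves equivalence. It pushes the weight forward.

\emph{Splitting.} Let $v$ be a variable of a term $P$, and let $Q\in W$. Replace $v$ by two new variables $v_1,v_2$. Let $P^{(i,a)}$ be the image of $P$ under $(v,g)\mapsto(v_i,ag)$, with all other letters fixed. Form the term $Q[(i,a)\mapsto P^{(i,a)}]$. By (S1), the weight of $v$ is divided between $v_1$ and $v_2$ in the proportions given by the weight of $Q$. Write $z^-$ for the coordinates of $z$ other than $v_1,v_2$. By (S2) and (S3), the value of the new term at $z$ is
\[
Q[(i,a)\mapsto P(z_{v_i}a,z^-)]=Q(z_{v_1},z_{v_2})[u\mapsto P(u,z^-)].
\]
This depends only on the equivalence classes of $P$ and $Q$.

\emph{Averaging.} Substitute $M$ terms from one equivalence class into the word $12\cdots M$. By (S2), all terms obtained in this way, for a fixed $M$, are equivalent. Their weights are the corresponding averages.

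By Proposition~\ref{gap} there are $Q_0\equiv Q_1$ with distinct weights $\gamma_0,\gamma_1$. Start from a fixed term in one variable. For $\eta\in\{0,1\}^n$, perform $n$ rounds, and in round $j$ split every variable using $Q_{\eta_j}$. This gives pairwise equivalent terms in the variables $\{1,2\}^n$, with weights
\[
\gamma_\eta=\gamma_{\eta_1}\otimes\dots\otimes\gamma_{\eta_n}.
\]

Take $n=h|V|$ and divide the coordinates into blocks of size $h$ indexed by $V$. Let $\eta(v)$ be the indicator of block $v$. By the weak law of large numbers, the frequencies in the blocks identify $v$ with $\gamma_{\eta(v)}$-probability tending to $1$ as $h\to\infty$. So for any $\varepsilon>0$ and large $h$ there is $\phi\colon\{1,2\}^n\to V$ with $\gamma_{\eta(v)}(\phi^{-1}(v))>1-\varepsilon$ for all $v$. Renaming by $\phi$ gives equivalent terms $P_v$ in $V$ such that $v$ has weight greater than $1-\varepsilon$ in $P_v$.

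For small $\varepsilon$, the weights of the $P_v$ form a rational basis of $\mathbb R^V$ close to the standard basis. Each prescribed vector is then a rational convex combination of them. Average, with $M$ a common denominator of the coefficients.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{group}]
Let $\mu=\alpha\unif_G+(1-\alpha)\unif_Y$. By Lemma~\ref{compact}(a), it suffices to show that the words of law $\mu$ form an $\{\ev_y:y\in Y\}$-Ramsey set. Let $c$ be an $r$-colouring of $\Lambda(Y)$.

By the Hales--Jewett theorem \cite{HJ}, there is $n$ such that every $r$-colouring of $Y^n$ has a monochromatic line. A line consists of all sequences that are constant on a given nonempty set $I\subseteq[n]$ and take given values $y_i$ at the coordinates $i\notin I$.

Put $V=\{0,1,\dots,n\}$. By Proposition~\ref{amplify} there are equivalent terms $P_I$ in $V$, one for each nonempty $I\subseteq[n]$, such that $I$ has total weight exactly $\alpha$ in $P_I$. Fix $y_0\in Y$ and colour $z\in Y^n$ by $c(P_I(y_0,z))$. This colour does not depend on $I$.

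Take a monochromatic line, given by $I$ and $(y_i)$. Define $\psi\colon V\times G\to G\sqcup Y$ by
\[
\psi(i,a)=a\quad(i\in I),\qquad \psi(i,a)=y_ia\quad(i\in V\setminus I).
\]
Then $\psi P_I$ has law $\mu$. The ultrafilters $\ev_y\psi P_I$ are the values of $P_I(y_0,\cdot)$ along the line, so they all have the same colour. This completes the induction, and with it the proof of Theorem~\ref{D}.
\end{proof}

\section{Measure algebras}

\begin{lemma}\label{sym}
Let $A$ be a finite set, $n\ge|A|$ and $\ell\ge1$. There is $t\in U([n+\ell])$ with uniform law such that:
\begin{enumerate}
\item[(a)] $t$ contains the set of words whose first $n$ letters are $1,\dots,n$;
\item[(b)] $ft=f't$ whenever $f,f'\in A^{n+\ell}$ have the same law and restrict to the same surjection $[n]\to A$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $J=[n+\ell]\setminus[n]$ and $G=\Sym(J)$. We let $G$ fix $[n]$ pointwise and act on $A^J$ by $xa=x\circ a$. A \emph{task} is a pair $(g,Y)$, where $g\colon[n]\to A$ is a surjection and $Y\subseteq A^J$ is an orbit. Say that $t\in U([n+\ell])$ \emph{solves} it if $(g\cup x)t$ is independent of $x\in Y$. Condition (b) says that $t$ solves all tasks.

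Suppose we are given $t$ and a task $(g,Y)$. For each $y\in Y$ choose a map $\phi_y\colon[n+\ell]\to[n]\subseteq[n+\ell]$ with $g\circ\phi_y=g\cup y$. Take $s\in U(G\sqcup Y)$ from Theorem~\ref{group} and put
\[
t'=s[a\mapsto at,\ y\mapsto\phi_yt].
\]
For any $g'\colon[n]\to A$ and $x\in A^J$, (S2) gives
\[
(g'\cup x)t'=s[a\mapsto(g'\cup xa)t,\ y\mapsto(g'\circ\phi_y)t].
\]
So $t'$ solves every task that $t$ solves. For $g'=g$ and $x\in Y$, the right side equals $(\ev_xs)[y\mapsto(g\cup y)t]$ by (S3). So $t'$ also solves $(g,Y)$. If the law of $t$ is uniform on $J$ with total mass $\gamma$ there, then the same holds for $t'$ with mass $\alpha\gamma$.

Start from the equal-weight word listing $J$, and treat all tasks with $\alpha$ close to $1$. We obtain $t$ solving all tasks, with $\gamma>\ell/(\ell+1)$. Put
\[
\theta=\frac{\ell}{(n+\ell)\gamma},\qquad \theta_i=\frac1{n+\ell}-\theta\law(t)(i)\quad(i\in[n]).
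\]
Since $\theta(1-\gamma)<1/(n+\ell)$, all $\theta_i$ are positive, and $\theta+\sum_i\theta_i=1$. In the word $((1,\theta_1),\dots,(n,\theta_n),(0,\theta))$, substitute $t$ for $0$ and the one-letter word $i$ for each $i\in[n]$. The result has uniform law and satisfies (a). By (S2) it satisfies (b).
\end{proof}

A surjection $f$ between finite linear orders is \emph{rigid} if $a<a'$ implies $\min f^{-1}(a)<\min f^{-1}(a')$. An \emph{ordered probability space} is a finite linear order with a strictly positive probability measure. A \emph{morphism} is a measure-preserving rigid surjection. The set $[N]$ carries the uniform measure.

\begin{theorem}\label{prob}
For all ordered probability spaces $(A,\nu)$, $(B,\mu)$ and all $r$, there is an ordered probability space $\Omega$ with the following property. For every $r$-colouring of the maps $\Omega\to A$ there is a morphism $f\colon\Omega\to B$ such that the maps $e\circ f$, for all morphisms $e\colon B\to A$, have the same colour. If $\mu$ is rational, one can take $\Omega=[N]$.
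\end{theorem}

\begin{proof}
Let $E$ be the set of morphisms $B\to A$. We may assume that it is nonempty.

Suppose first that $\mu$ is rational. Let $\cW$ be the set of words of law $\mu$ in which the letters first occur in increasing order. By Lemma~\ref{compact}(b), it suffices to show that $\cW$ is $E$-Ramsey. Let $c$ be a colouring of $\Lambda(A)$ with $r'$ colours.

By the Graham--Rothschild theorem \cite{GR}, there is $n\ge|B|$ with the following property: for every $r'$-colouring of the rigid surjections $[n]\to A$, there is a rigid surjection $h\colon[n]\to B$ such that $e\circ h$ has the same colour for all rigid surjections $e\colon B\to A$.

Choose $\ell\ge1$ so that all the numbers $(n+\ell)\mu(b)$ are integers at least $n$. The same then holds for $\nu$. Take $t$ from Lemma~\ref{sym}. Every rigid surjection $g\colon[n]\to A$ extends to some $\tilde g\in A^{n+\ell}$ of law $\nu$. Give $g$ the colour $c(\tilde gt)$. By Lemma~\ref{sym}(b), this does not depend on the extension.

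Take $h$ for this colouring and extend it to $\tilde h\in B^{n+\ell}$ of law $\mu$. Then $\tilde ht$ contains $\cW$, by Lemma~\ref{sym}(a) and because $t$ has uniform law. For $e\in E$, the map $e\circ\tilde h$ is an extension of $e\circ h$ of law $\nu$. Hence all $e\tilde ht$ have the same colour, as required.

Now let $\mu$ be arbitrary. Consider the strictly positive probability vectors $\mu'$ on $B$ for which $e_*\mu'$ is independent of $e\in E$. They form a relatively open subset of an affine space defined over $\mathbb Q$, and $\mu$ is one of them. So $\mu=\sum_{j=1}^q\theta_j\mu_j$ is a convex combination, with positive real coefficients, of rational vectors $\mu_j$ of this kind.

Choose $N_j$ successively by the rational case, for the spaces $(A,e_*\mu_j)$ and $(B,\mu_j)$ and for $r^{|A|^{N_1+\dots+N_{j-1}}}$ colours. Let $\Omega$ be the ordered sum of $[N_1],\dots,[N_q]$, with mass $\theta_j$ spread uniformly over the $j$th piece.

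Given $c\colon A^\Omega\to[r]$, choose a morphism $f_q\colon[N_q]\to(B,\mu_q)$ such that $c(x,e\circ f_q)$ is independent of $e\in E$ for every $x\in A^{N_1+\dots+N_{q-1}}$. This common value is an $r$-colouring of the sequences $x$. Continue in the same way to get $f_{q-1},\dots,f_1$. The concatenation $f$ of $f_1,\dots,f_q$ has law $\mu$. It is rigid because $f_1$ is a rigid surjection, and all $e\circ f$ have the same colour.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{A}]
Numbering the parts by their least elements identifies the $k$-equipartitions of $[N]$ with the morphisms $[N]\to[k]$, and coarsening with composition. This gives the first assertion.

An embedding of finite Boolean algebras is dual to a surjection between their sets of atoms. It preserves the natural orderings exactly when the largest elements of the fibres are in increasing order. After reversing the orders of the atoms, embeddings of naturally ordered measure algebras are therefore dual to morphisms. The remaining assertions follow from Theorem~\ref{prob}.
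\end{proof}

The integer $N$ is subject to divisibility constraints.

\begin{proposition}\label{dyadic}
Let $p$ be prime and $k\ge2p-1$. If $N$ satisfies the conclusion of Theorem~\ref{A} for $k$, $m=2k$ and $r=p$, then $p$ divides $N/m$. In particular, the naturally ordered finite measure algebras with dyadic rational values do not form a Ramsey class.
\end{proposition}

\begin{proof}
For disjoint sets $E_1,\dots,E_p\subseteq[N]$, let $n(E_1,\dots,E_p)$ be the number of sequences $s_1<\dots<s_p$ with $s_i\in E_i$. Always list the parts of a partition by their least elements. Colour a $k$-equipartition $E_1,\dots,E_k$ by $n(E_1,\dots,E_p)\bmod p$.

Suppose that $C_1,\dots,C_k,D_1,\dots,D_k$ is an $m$-equipartition on whose coarsenings this colouring is constant. For every permutation $j$ of $[k]$, the sets $C_i\cup D_{j(i)}$ form a $k$-equipartition, correctly listed. So
\[
n(C_1\cup D_{j(1)},\dots,C_p\cup D_{j(p)})
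\]
is the same modulo $p$ for all injections $j\colon[p]\to[2p-1]$. The number of these injections is divisible by $p$, so the sum over them is $0$ modulo $p$.

Expand each summand by additivity in each argument. A term that involves $C_i$ does not depend on $j(i)$, which has exactly $p$ possible values once the other values are fixed. Such terms contribute $0$ modulo $p$. What remains is
\[
\sum_j n(D_{j(1)},\dots,D_{j(p)})=\binom{2p-1}{p}(N/m)^p\equiv N/m\pmod p .
\]
Hence $p$ divides $N/m$.

Every dyadic ordered probability space is the image of a morphism from some $[2^l]$. So the Ramsey property for dyadic algebras would allow $N=2^l$ for $k=8$, $m=16$ and $r=3$, which we have just excluded.
\end{proof}

\section{Simplices}

A symmetric array of positive distances defines a simplex exactly when the matrix
\[
\bigl(d(o,a)^2+d(o,b)^2-d(a,b)^2\bigr)_{a,b\ne o}
\]
is positive definite, where $o$ is any base point. So sufficiently small changes in the nonzero distances of a simplex give a simplex.

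\begin{lemma}\label{process}
For every simplex $B$ there are a finite set $\Sigma\subseteq\mathbb R$ with $|\Sigma|\ge2$ and a random vector $(X_b)_{b\in B}$, taking every value in $\Sigma^B$ with positive probability, such that:
\begin{enumerate}
\item[(a)] $\mathbb E(X_b-X_{b'})^2=d(b,b')^2$ for all $b,b'$;
\item[(b)] the law of $(X_{b_1},\dots,X_{b_k})$ depends only on the distances $d(b_i,b_j)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $F$ be a nonconstant periodic step function with finite range $\Sigma$, and let $0<\delta<1$. For a finite set $B'\subseteq\mathbb R^n$, define a random vector as follows. With probability $\delta$ it is uniform on $\Sigma^{B'}$. Otherwise
\[
X_b=F(\vartheta+\langle\xi,b\rangle),
\]
where $\vartheta$ is uniform on a period and $\xi$ is an independent standard Gaussian vector. The law of this vector has full support. The law of any subfamily is unchanged by translations and orthogonal maps, so it depends only on the distances within that subfamily.

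For $b\ne b'$ we have $\mathbb E(X_b-X_{b'})^2=\psi(\|b-b'\|)$, where
\[
\psi(u)=(1-\delta)\,\mathbb E\bigl(F(\vartheta+u\zeta)-F(\vartheta)\bigr)^2+\delta c_\Sigma .
\]
Here $\zeta$ is a standard normal variable and $c_\Sigma$ is a constant. The function $\psi$ is continuous, by continuity of translation in $L^2$ of the circle.

For $F(x)=\sqrt2R\cos(x/R)$ and $\delta=0$, the same formula gives $2R^2(1-e^{-u^2/(2R^2)})$, which tends to $u^2$ as $R\to\infty$. Fix $\eta>0$, smaller than all nonzero distances of $B$, such that changing these distances by at most $\eta$ leaves a simplex. Choose $R$ large, then a step function $F$ uniformly close to this cosine and with the same period, and then $\delta$ small. We can arrange that
\[
\psi(u-\eta)<u^2<\psi(u+\eta)
\]
for every nonzero distance $u$ of $B$. For each such $u$ choose $u'\in[u-\eta,u+\eta]$ with $\psi(u')=u^2$. Let $B'$ be the simplex obtained from $B$ by replacing every distance $u$ by $u'$. Its random vector satisfies (a). It satisfies (b) because $u'$ depends only on $u$.
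\end{proof}

The next proof combines the contraction trick of Frankl and R\"odl \cite{FR} with a standard coding of embeddings by rigid surjections; see \cite{Ma}.

\begin{proof}[Proof of Theorem~\ref{B}]
Let $A,B$ be ordered simplices with distances in $D$, where $A$ embeds in $B$. Choose $\varepsilon>0$ so that subtracting $\varepsilon$ from all nonzero squared distances gives simplices $A^-$ and $B^-$. Apply Lemma~\ref{process} to $B^-$, obtaining a measure $\mu$ on $\Sigma^B$.

Each order-preserving isometric embedding $\iota\colon A\to B$ gives a restriction map $\iota^*\colon\Sigma^B\to\Sigma^A$. By Lemma~\ref{process}(b), the image $\nu$ of $\mu$ does not depend on $\iota$. Order $\Sigma^A$ and $\Sigma^B$ lexicographically, comparing at the first coordinate of difference. The least element of the fibre of $\iota^*$ over $x$ is $x$ extended by $\min\Sigma$, and this is increasing in $x$. So each $\iota^*$ is a morphism $(\Sigma^B,\mu)\to(\Sigma^A,\nu)$.

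Take $\Omega$ from Theorem~\ref{prob} for these spaces and $r$ colours. Let $C^-=\Sigma^\Omega$, with the metric of $L^2(\Omega)$ and the lexicographic order. A morphism $f\colon\Omega\to\Sigma^B$ defines a map
\[
\hat f\colon B^-\to C^-,\qquad \hat f(b)(\omega)=f(\omega)(b),
\]
which is isometric by Lemma~\ref{process}(a).

This map also preserves order. For $b<b'$, the least $x\in\Sigma^B$ with $x(b)\ne x(b')$ has the second smallest symbol at $b'$ and the smallest symbol elsewhere. Since $f$ is rigid, it takes the value $x$ at the first $\omega$ where $\hat f(b)$ and $\hat f(b')$ differ. So $\hat f(b)<\hat f(b')$.

In the same way, each morphism $g\colon\Omega\to\Sigma^A$ gives an embedding $\hat g\colon A^-\to C^-$. Moreover $\widehat{\iota^*\circ f}=\hat f\circ\iota$.

Add $\varepsilon$ to every nonzero squared distance of $C^-$. The result is a simplex, realized by $x\mapsto(x,\sqrt{\varepsilon/2}\,v_x)$ with new orthonormal vectors $v_x$. Perturb the distances that are not in $D$ so that they lie in $D$, leaving the others unchanged. This gives an ordered simplex $C$ with distances in $D$. All the maps $\hat f$ and $\hat g$ are embeddings of $B$ and $A$ into $C$.

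Given an $r$-colouring of the copies of $A$ in $C$, colour each morphism $g$ by the colour of $\hat g(A)$. Theorem~\ref{prob} gives $f$ such that all copies of $A$ in $\hat f(B)$ have the same colour.
\end{proof}

\section{Dynamics}

We use the following results of \cite[4.7, 5.2, 7.1, 7.5]{KPT}. Let $\mathcal K$ be a Fra\"iss\'e class with limit $F$, and suppose that the class $\mathcal K^<$ of all linear orderings of its members is a Fra\"iss\'e class and is Ramsey. Then the limit of $\mathcal K^<$ has the form $(F,<)$, and:
\begin{enumerate}
\item[(i)] $\Aut(F,<)$ is extremely amenable, that is, each of its flows has a fixed point;
\item[(ii)] the $\Aut(F)$-orbit of $<$ is dense in $\LO(F)$;
\item[(iii)] every minimal subflow of $\LO(F)$ is the universal minimal flow of $\Aut(F)$.
\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{C}]
We first recall why the simplices with rational distances form a Fra\"iss\'e class \cite{NVT}. To amalgamate $B$ and $C$ over $A$, place them so that their components perpendicular to the affine hull of $A$ lie in orthogonal subspaces. The union is a simplex. Perturb the distances between $B\setminus A$ and $C\setminus A$ to make them rational. Orders on $B$ and $C$ that agree on $A$ extend to the union. Amalgamating over a point gives joint embedding. So the ordered and unordered classes are both Fra\"iss\'e classes. By Theorem~\ref{B}, statements (i)--(iii) hold for $(\M,<)$.

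\emph{The flow $\LO(\M)$ is minimal.} By (i), any subflow contains an order $\prec$ fixed by $\Aut(\M,<)$. By ultrahomogeneity, whether $\prec$ agrees with $<$ on a pair depends only on the distance between its two points.

Let $0<t\le s$ be rational. There are $a<b<c$ in $\M$ with $d(a,b)=d(b,c)=s$ and $d(a,c)=t$. By transitivity of $\prec$, agreement at distance $s$ implies agreement at distance $t$, and disagreement at $s$ implies disagreement at $t$. So $\prec$ is $<$ or its reverse. Both have dense orbits, by (ii) and because reversal is an automorphism of the flow. Thus $\LO(\M)$ is minimal, and by (iii) it is the universal minimal flow.

\emph{It has two invariant measures.} The first is the uniform random order, whose restriction to each finite set is uniformly distributed. Since the universal minimal flow maps equivariantly into every flow, this shows that $\Iso(\M)$ is amenable.

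The second is the random projection order of Schulman, described in \cite[\S7]{AKL}. Embed $\M$ isometrically in a Hilbert space, one point at a time. Let $(\xi_a)_{a\in\M}$ be the centred Gaussian process with covariance $\langle a,b\rangle$, and put $a\prec b$ if $\xi_a<\xi_b$. Almost surely this is a linear order. The joint law of the increments $\xi_a-\xi_b$ depends only on the metric, so the law of $\prec$ is invariant under $\Iso(\M)$.

For distinct $a,b,c$, the point $b$ lies between $a$ and $c$ exactly when $\xi_a-\xi_b$ and $\xi_c-\xi_b$ have opposite signs. This has probability $\angle abc/\pi$. For the uniform order the probability is $1/3$. Since $\M$ contains triangles that are not equilateral, the two measures differ.
\end{proof}

Finally, we give the Ramsey-theoretic proof requested in \cite[\S11(B)]{KPT}, in the case of real scalars. The statement itself is due to Pestov \cite{Pe} and to Gromov and Milman \cite{GM}.

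\begin{corollary}
The isometry group and the orthogonal group of real $\ell_2$ are extremely amenable in the topology of pointwise convergence.
\end{corollary}

\begin{proof}
Let $H\cong\ell_2$ be the closed affine hull of $\M$. Extending isometries affinely gives a continuous homomorphism $\Aut(\M,<)\to\Iso(H)$. The orthogonal group is a continuous image of $\Iso(H)$. So by (i) it suffices to show that this homomorphism has dense image.

Let $h\in\Iso(H)$, let $A\subseteq\M$ be finite, and let $\varepsilon>0$. Choose a finite $F\subseteq\M$ whose affine hull is within $\varepsilon$ of every point of $h(A)$. For small $\varphi>0$, move $h(A)$ by the isometry
\[
x\mapsto(x\cos\varphi,\ x\sin\varphi,\ \varphi)\in H\oplus H\oplus\mathbb R.
\]
This gives a nearby copy $A'$ of $A$, disjoint from $F$, such that $F\cup A'$ is a simplex. Perturb the distances between $F$ and $A'$ slightly to make them rational. Order the union so as to extend the orders of $F$ and of $A'\cong A$.

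By the extension property and ultrahomogeneity, there is $g\in\Aut(\M,<)$ such that $g(A)$ realizes this copy of $A$ over $F$. The distances from a point to the points of $F$ determine continuously its projection on the affine hull of $F$ and its distance from that hull. So $\|g(a)-h(a)\|<3\varepsilon$ for all $a\in A$, provided the perturbations are small enough. Affine isometries that converge on $\M$ converge on $H$, so the image is dense.
\end{proof}

\end{document}
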